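\documentclass{amsart}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\vp}{\varphi}
\newcommand{\eps}{\varepsilon}

\title{Instability of supercritical water flows over a bump}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Water waves, bottom topography, forced solitary waves, Morse index, nonlinear instability}
\subjclass[2020]{Primary: 76B15, 35B35. Secondary: 76B25, 35R35, 35B32.}

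\begin{document}
\begin{abstract}
A supercritical stream can pass over a symmetric bump in more than one steady way. Computations indicate that one of these flows, a deformation of the uniform stream, is stable, and that a second one, a solitary wave held above the bump, is unstable. We prove the instability for the free-boundary Euler equations, with no restriction on the amplitude of the wave or on the height of the bump.\\
For every bump, we show that a supercritical flow has at least as many real growing modes as its Morse index, and that it is nonlinearly unstable when the index is positive. If the slope of the bump is below an absolute constant, we show that only the lowest flow has index zero. Over such a bump, every other supercritical flow is therefore linearly and nonlinearly unstable.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the two-dimensional gravity water wave equations above a fixed bottom $y=b(x)$,
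\begin{equation}
\tag{WW}\label{WW}
\begin{cases}
\Delta\Phi=0, & b(x)<y<Y(t,x),\\
\Phi_y=b_x\Phi_x, & y=b(x),\\
Y_t+\Phi_xY_x=\Phi_y,\qquad \Phi_t+\frac12|\nabla\Phi|^2+\alpha(Y-1)=\frac12, & y=Y(t,x).
\end{cases}
\end{equation}
Here $\Phi$ is the velocity potential and $y=Y(t,x)$ is the free surface. Units are chosen so that $Y\to1$ and $\nabla\Phi\to(1,0)$ as $|x|\to\infty$. Then $\alpha=F^{-2}$, where $F$ is the Froude number of the stream. We work in the supercritical regime $0\le\alpha<1$. By a \emph{bump} we mean a function $b\in C_c^\infty(\R)$, not identically zero, which is even and non-increasing on $[0,\infty)$.

Steady supercritical flows over an obstacle were computed by Forbes and Schwartz \cite{FS}. Vanden-Broeck \cite{VB} found that they are not unique. One branch is a perturbation of the uniform stream, a second is a perturbation of a solitary wave, and the two meet at a minimal Froude number. Rigorous constructions of forced steady waves include those of Mielke \cite{Mielke}, at small amplitude, and of Wheeler \cite{Wheeler}, at large amplitude under a surface pressure.

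The question of which steady flows can be observed has been studied mostly for the forced Korteweg--de Vries equation, see Camassa and Wu \cite{CW} and Chardard, Dias, Nguyen and Vanden-Broeck \cite{CDNV}. For the Euler equations the evidence is numerical. In the simulations of Flamarion and Ribeiro-Jr \cite{FR}, the perturbed uniform stream recovers from a small disturbance and the perturbed solitary wave does not. Related computations are in \cite{GM} for a pressure forcing and in \cite{KB} for hydraulic falls.

The rigorous stability results known to us concern a flat bottom. Pego and Sun \cite{PS} proved that small solitary waves are linearly stable. Lin \cite{Lin} proved that certain large ones are linearly unstable, under hypotheses on the solitary wave branch that are supported by numerics. For periodic waves see the recent papers \cite{Stokes1,Stokes2,Stokes3}. We know of no proof that a supercritical flow over a bump is unstable for \eqref{WW}, even at small amplitude.

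Our aim is to prove the instability of the second branch, along its whole length. We first determine which steady flows have Morse index zero. We then show that a positive index forces instability.

\subsection{Steady flows and their Morse index}
We write $H^\infty=\bigcap_kH^k$.
\begin{definition}\label{def:flow}
Let $b\in C_c^\infty(\R)$ and $\alpha\in[0,1)$. Given $\eta\in1+H^\infty(\R)$ with $\eta>b$, let $\psi$ be the bounded harmonic function in $\Omega=\{b(x)<y<\eta(x)\}$ which equals $0$ on the bottom and $1$ on the surface. We call $\eta$ a \emph{flow} over $b$ if
\begin{equation}\label{eq:bern}
|\nabla\psi|^2+2\alpha(\eta-1)=1\qquad\text{on }y=\eta(x).
\end{equation}
Its \emph{Morse index} $n(\eta)$ is the largest dimension of a space of functions $\delta\in H^1(\Omega)$, vanishing on the bottom, on which the second variation
\begin{equation}\label{eq:morse}
\iint_\Omega\psi_y^2|\nabla\delta|^2\,dx\,dy-\alpha\int_\R\delta(x,\eta(x))^2\,dx
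\end{equation}
is negative definite.
\end{definition}
If $\vp+i\psi$ is holomorphic, then $(Y,\Phi)=(\eta,\vp)$ is a steady solution of \eqref{WW}. We assume neither symmetry nor smallness of $\eta$.

\begin{proposition}\label{prop:steady}
There is an absolute constant $\beta_0>0$ such that, for every bump with $\max|b_x|\le\beta_0$, there is $\alpha_c\in(0,1)$ with the following properties.
\begin{enumerate}
\item[(a)] For $0\le\alpha\le\alpha_c$ there is exactly one flow $\eta^\alpha$ of Morse index zero, and for $\alpha_c<\alpha<1$ there is none. The flow $\eta^\alpha$ depends continuously on $\alpha$. It lies below every other flow with parameter in $[\alpha,1)$.
\item[(b)] Near $(\eta^{\alpha_c},\alpha_c)$ the flows form a smooth curve $(\eta_s,\alpha_s)$, with $\alpha_s=\alpha_c-cs^2+O(s^3)$ and $c>0$. For $s\le0$ we have $\eta_s=\eta^{\alpha_s}$, and for $s>0$ we have $n(\eta_s)=1$.
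\item[(c)] The connected component of this curve in the set of all flows contains flows with arbitrarily small speed at the crest, or flows with arbitrarily large surface slope.
\end{enumerate}
\end{proposition}
We call $\eta^\alpha$ the \emph{lowest flow}. The height and the width of the bump are arbitrary. The uniqueness in (a) is what the instability theorem needs, while (b) and (c) show that other flows exist and reach large amplitude.

The continuation argument follows the scheme of Crandall and Rabinowitz for convex semilinear equations \cite{CR}. Since \eqref{eq:bern} has no evident convexity, we have to prove that every degenerate flow of index zero is a turning point that opens towards smaller $\alpha$.

\subsection{Instability of the flows of positive index}
\begin{definition}\label{def:unstable}
A \emph{growing mode} of a flow $\eta$ is a non-zero solution $e^{\lambda t}(\zeta(x),\chi(x,y))$ of the linearization of \eqref{WW} at $(\eta,\vp)$, with $\Re\lambda>0$, $\zeta\in H^\infty(\R)$ and $\chi\in H^\infty(\Omega)$. The flow is \emph{linearly unstable} if it has a growing mode. It is \emph{nonlinearly unstable} if, for every integer $k\ge4$, there are $C,\lambda>0$ and a solution $(Y,\Phi)$ of \eqref{WW} on $-\infty<t\le0$ such that $Y(0,\cdot)\ne\eta$ and
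\[
\|Y(t,\cdot)-\eta\|_{H^k}+\|\Phi(t,\cdot,Y(t,\cdot))-\vp(\cdot,\eta(\cdot))\|_{H^k}\le Ce^{\lambda t}.
\]
\end{definition}
Starting such a solution at a large negative time gives data arbitrarily close to the flow in $H^k$ whose surface moves a fixed distance away, both in $L^2$ and in $L^\infty$.

\begin{theorem}\label{thm:index}
Let $b$ be any bump and let $\eta$ be any flow over $b$. Then $\eta$ has at least $n(\eta)$ linearly independent growing modes with real $\lambda$. If $n(\eta)\ge1$, then $\eta$ is nonlinearly unstable.
\end{theorem}
Our main result follows at once from Theorem \ref{thm:index} and Proposition \ref{prop:steady}(a).
\begin{theorem}\label{thm:main}
Let $b$ be a bump with $\max|b_x|\le\beta_0$. Every supercritical flow over $b$, other than the lowest flows $\eta^\alpha$ with $0\le\alpha\le\alpha_c$, is linearly and nonlinearly unstable.
\end{theorem}

The energy of \eqref{WW} has infinitely many positive and negative directions at a supercritical flow, so the usual Hamiltonian index formulas do not apply. Following Lin \cite{Lin}, we reduce the search for real growing modes to the kernel of a nonlocal operator that depends on $\lambda$, and we compare $\lambda=0$ with $\lambda=\infty$. At $\lambda=0$ one finds the operator of Plotnikov \cite{Plotnikov}. A comparison of this kind ordinarily detects only the parity of the index, which is not enough for Theorem \ref{thm:main}.

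We therefore compose the operator with the reflection $x\mapsto-x$. This makes it self-adjoint, and the number of growing modes is then bounded below by the difference between the even and the odd Morse indices. Lower bounds by a difference of indices go back to Grillakis \cite{Grillakis} and Jones \cite{Jones}. Over a flat bottom, translations produce an odd zero eigenvalue. We show that a bump always makes the odd part strictly positive.

For the nonlinear statement we construct the solution as a convergent series in $e^{\lambda t}$, as in Lyapunov's first method. No derivatives are lost, because the resolvent is needed only at real points, where it is elliptic. In particular we do not need the Taylor sign condition.

\begin{remark}
We do not prove that the lowest flow is stable, nor that there are no flows for $\alpha>\alpha_c$. Any such flow is unstable by Theorem \ref{thm:main}. The constant $\beta_0$ comes from a compactness argument and is not explicit.
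\end{remark}

\subsection{The case of a small bump}
By a solitary wave we mean a flow $\eta_*\not\equiv1$ over $b=0$ which is even.
\begin{corollary}\label{cor:small}
Let $\eta_*$ be a solitary wave with parameter $\alpha$. Every flow over a bump, with the same $\alpha$, which is sufficiently close to $\eta_*$ in $H^6$ is linearly and nonlinearly unstable. If the linearization of \eqref{eq:bern} at $\eta_*$ has no even kernel, then such a flow exists over $\eps b$ for every bump $b$ and every small $\eps>0$.
\end{corollary}
No assumption is made on the stability of $\eta_*$ itself. Thus even the linearly stable waves of \cite{PS} cannot be held stably above a bump.

\section{Properties of steady flows}\label{sec:steady}
\subsection{Two changes of variables}
Let $\eta$ be a flow and let $S=\R\times(0,1)$. We have $\psi-y\in H^\infty(\Omega)$. Hopf's lemma gives $\psi_y>0$ on the surface and on the bottom, and $\psi_y\to1$ at infinity. By the maximum principle, $\psi_y$ lies between two positive constants.

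The \emph{height function} $h(x,p)$, $(x,p)\in S$, is defined by $\psi(x,h(x,p))=p$. It satisfies $h-p\in H^\infty(S)$, $h(x,0)=b$, $h(x,1)=\eta$ and
\begin{equation}\label{eq:h}
\Big(\frac{h_x}{h_p}\Big)_x=\Big(\frac{1+h_x^2}{2h_p^2}\Big)_p\ \text{ in }S,\qquad
\frac{1+h_x^2}{h_p^2}+2\alpha(\eta-1)=1\ \text{ on }p=1.
\end{equation}
Equivalently, for every $f\in H^1(S)$ vanishing on $p=0$,
\begin{equation}\label{eq:weak}
\iint_S\Big[\frac{h_x}{h_p}f_x+\Big(\frac12-\frac{1+h_x^2}{2h_p^2}\Big)f_p\Big]dx\,dp=\alpha\int_\R(\eta-1)f(x,1)\,dx .
\end{equation}

We also use the \emph{conformal variables} $(\vp,\psi)\in S$. A prime denotes $d/d\vp$ along the top side $\psi=1$, where $d\vp=|\nabla\psi|^2dx/\psi_y$. Write
\[
\psi_y+i\psi_x=qe^{-i\theta},\qquad q=e^\tau,\qquad|\theta|<\pi/2 .
\]
Then $\tau-i\theta$ is a holomorphic function of $\vp+i\psi$, and $\theta=\arctan b_x$ on the bottom. On the top side we set
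\[
\gamma=\alpha q^{-3},\qquad w=q^{-2},\qquad A=\theta'+\gamma\cos\theta .
\]
Differentiating \eqref{eq:bern} and using the Cauchy--Riemann equations, we find on $\psi=1$
\begin{equation}\label{eq:top}
\theta_\psi=-\tau'=\gamma\sin\theta,\qquad\gamma'=3\gamma^2\sin\theta,\qquad\partial_\psi\big(\tfrac12q^2+\alpha y\big)=q^2A .
\end{equation}
It follows that the harmonic functions $V=\psi_x=-q\sin\theta$ and $\psi_y=q\cos\theta$ satisfy
\begin{equation}\label{eq:jacobi}
\partial_\psi V=AV,\qquad\partial_\psi(\psi_y)=A\psi_y-\gamma q\qquad\text{on }\psi=1 .
\end{equation}
The functions $A-\alpha$ and $w-1$ belong to $H^\infty(\R)$.

Let $D=-i\partial_\vp$ and $N=D\coth D$. Then $N\xi=v_\psi(\cdot,1)$, where $v$ is harmonic in $S$, equals $\xi$ on the top and vanishes on the bottom. Define
\[
\cH=N-A,\qquad Q(v)=\iint_S|\nabla v|^2\,d\vp\,d\psi-\int_\R Av(\cdot,1)^2\,d\vp .
\]
By the second identity in \eqref{eq:jacobi} and an integration by parts, $Q(\psi_y\delta)$ equals \eqref{eq:morse}. Among functions with trace $\xi$ that vanish on the bottom, $Q$ is minimized by the harmonic one, with value $\langle\cH\xi,\xi\rangle$. Hence $n(\eta)$ is the number of negative eigenvalues of $\cH$. It is finite, since the essential spectrum of $\cH$ is $[1-\alpha,\infty)$.

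Let $\mu=\inf\operatorname{spec}\cH$. If $\mu<1-\alpha$, then $\mu$ is a simple eigenvalue with a positive eigenfunction, because $Q(|v|)=Q(v)$ and by the strong maximum principle and Hopf's lemma.

For continuation we fix $k\ge6$ and consider, for $\eta\in1+H^k$ with $\eta>b$,
\[
\cB(\eta,\alpha)=\tfrac12\big(|\nabla\psi|^2-1\big)\big|_{y=\eta}+\alpha(\eta-1)\in H^{k-1}(\R).
\]
This map is smooth, and depends smoothly on $b$, by the usual flattening of the domain (see \cite{Lannes} and Section \ref{sec:nonlinear}). By elliptic regularity for \eqref{eq:h}, its zeros with $\alpha\in[0,1)$ are flows. A variation $\zeta$ of the surface changes $\psi$ by $-v$, where $v$ is harmonic, vanishes on the bottom and equals $\psi_y\zeta$ on the surface. By \eqref{eq:top}, at a flow we have
\begin{equation}\label{eq:DB}
\cB_\eta\zeta=-q^2\,\cH(\psi_y\zeta),\qquad\cB_\alpha=\eta-1 .
\end{equation}
In particular $\cB_\eta$ is Fredholm of index zero. The coefficient $A$ is determined by $(\eta,\alpha)$ alone, and it depends continuously on $(\eta,\alpha)\in(1+H^k)\times[0,1)$ in the $L^\infty$ norm.

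\subsection{Comparison and symmetry}
The next lemma is a maximum principle for small sets, in the spirit of \cite{BN}.
\begin{lemma}\label{lem:comp}
Let $I=\R$ or $I=(\ell,\infty)$. Let $h_1,h_2$ be the height functions of flows $\eta_1,\eta_2$, with parameters $\alpha_1\le\alpha_2$, over bottoms satisfying $b_1\le b_2$ on $I$. Assume that $h_1=h_2$ on $x=\ell$ if $I\ne\R$, and that $\eta_2\ge1$ if $\alpha_1<\alpha_2$.
\begin{enumerate}
\item[(i)] If $h_1\le h_2$ on $I\times[0,1]$, then either $h_1\equiv h_2$ there, or $\eta_1<\eta_2$ on $I$.
\item[(ii)] Suppose that $\alpha_1\int_0^1h_{1,p}^3\,dp\le1-\sigma$ for $x\in I$ with $|x|\ge R$, where $\sigma>0$. There is $m>0$, depending only on $\sigma$ and on upper bounds for $|\nabla h_j|$ and $1/h_{j,p}$, such that $h_1\le h_2$ on $I\times[0,1]$ whenever the set $\{x\in I:|x|<R,\ \eta_1>\eta_2\}$ has measure at most $m$.
\end{enumerate}
\end{lemma}
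\begin{proof}
(i) The difference $h_2-h_1$ solves a linear elliptic equation with no zeroth order term. Suppose that it is not identically zero and vanishes at a point of the top. There $h_{1,x}=h_{2,x}$, and $h_{2,p}<h_{1,p}$ by Hopf's lemma. This contradicts the boundary condition in \eqref{eq:h}.

(ii) Let $\delta=(h_1-h_2)_+$ on $I\times(0,1)$, extended by zero, and write $(a_j,r_j)=(h_{j,x},h_{j,p})$. Subtracting the identities \eqref{eq:weak} with $f=\delta$ gives
\begin{equation}\label{eq:E}
\int_\R E\,dx\le\alpha_1\int_\R\delta(x,1)^2dx,\qquad
E(x)=\int_{\{\delta(x,\cdot)>0\}}\big[(r_1-r_2)^2+(r_2a_1-r_1a_2)^2\big]\frac{r_1+r_2}{2r_1^2r_2^2}\,dp .
\end{equation}
Clearly $E\ge c\int_0^1|\nabla\delta|^2dp$. Moreover $\delta(x,1)\le\int_{\{\delta>0\}}(r_1-r_2)_+\,dp$, and $(r_1+r_2)/(2r_1^2r_2^2)\ge r_1^{-3}$ when $r_2\le r_1$. The Cauchy--Schwarz inequality therefore gives $\delta(x,1)^2\le E(x)\int_0^1r_1^3\,dp$.

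We use this bound for $|x|\ge R$. For $|x|<R$ we use H\"older's inequality and the trace embedding $H^1(S)\subset L^4(\R)$. Then \eqref{eq:E} yields $\int E\le(1-\sigma+Cm^{1/2})\int E$, so $\delta=0$ if $m$ is small.
\end{proof}

We now apply the method of moving planes, as Craig and Sternberg \cite{CS} did for solitary waves.
\begin{lemma}\label{lem:sym}
Every flow over a bump satisfies $h\ge p$ and $\eta>1$. Moreover $h$ is even in $x$, and $h_x\le0$ for $x\ge0$.
\end{lemma}
\begin{proof}
The first claim is Lemma \ref{lem:comp} with $h_1=p$, $h_2=h$ and $R=0$.

For $\ell\ge0$ take $I=(\ell,\infty)$, $h_1=h$ and $h_2(x,p)=h(2\ell-x,p)$. Then $b_1\le b_2$ on $I$. Since $h_p\to1$ at infinity, the hypothesis of (ii) holds for some $\sigma$ and $R$ independent of $\ell$. Hence $h_1\le h_2$ for $\ell\ge R$.

Let $\ell_*\ge0$ be the smallest number such that this inequality holds for all $\ell\ge\ell_*$, and suppose that $\ell_*>0$. Since $b$ is not symmetric about $\ell_*$, (i) gives $\eta_1<\eta_2$ on $(\ell_*,\infty)$ when $\ell=\ell_*$. The set in (ii) then has small measure for $\ell$ near $\ell_*$, which contradicts the choice of $\ell_*$. So $\ell_*=0$. This gives $h_x\le0$ and $h(x,p)\le h(-x,p)$ for $x\ge0$. The same argument for the flow $\eta(-x)$ gives the opposite inequality.
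\end{proof}
From now on flows are over a bump, unless otherwise stated, and $\vp=0$ on $x=0$. Then $\theta$ is odd in $\vp$, and $\theta\le0$ for $\vp\ge0$. The functions $A,\gamma,w$ are even, $w\ge1$, and $\gamma$ is largest at $\vp=0$. We write $q_0$ for the speed at the crest.

\begin{lemma}\label{lem:odd}
The operator $\cH$ is positive definite on odd functions.
\end{lemma}
\begin{proof}
The function $V$ is odd, and $V\ge0$ for $\vp\ge0$. Let $V^b$ be the bounded harmonic function which equals $V$ on the bottom and $0$ on the top. It is odd, and it is not zero because $b\not\equiv0$. Hence $V^b>0$ in the half strip $\vp>0$. By \eqref{eq:jacobi} and Hopf's lemma,
\[
\cH V(\cdot,1)=-\partial_\psi V^b(\cdot,1)>0\qquad\text{for }\vp>0 .
\]
Suppose that the bottom $\mu_o$ of the spectrum of $\cH$ on odd functions satisfies $\mu_o\le0$. Then it is an eigenvalue. Replacing the harmonic extension $v$ of an eigenfunction by $\operatorname{sign}(\vp)|v|$ does not change $Q$, so there is an odd eigenfunction $f$ with $f\ge0$ for $\vp>0$. We obtain the contradiction
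\[
0\ge\mu_o\langle f,V(\cdot,1)\rangle=\langle f,\cH V(\cdot,1)\rangle>0. \qedhere
\]
\end{proof}

\section{Flows of Morse index zero}\label{sec:zero}
\subsection{A priori estimates}
We shall use the following consequence of \eqref{eq:top}. The harmonic function $\theta$ is bounded by $\pi/2$, and its Neumann data on the top are $\gamma\sin\theta$. A bootstrap with local elliptic estimates shows that, for every $m$,
\begin{equation}\label{eq:reg}
\gamma\le M\quad\Longrightarrow\quad\|\theta\|_{C^m(\R\times[1/2,1])}+\|\gamma\|_{C^m(\R)}\le C(M,m).
\end{equation}

\begin{lemma}\label{lem:Gamma}
There is an absolute constant $\Gamma$ such that $\gamma\le\Gamma$ for every flow of index zero.
\end{lemma}
\begin{proof}
Let $\gamma_0=\gamma(0)$. We may assume that $\gamma_0\ge2$. Put $L=\log\gamma_0$, and $\Theta=-\theta\in[0,\pi/2)$ for $\vp\ge0$. Constants $C$ are absolute. By \eqref{eq:top}, $0\le(1/\gamma)'\le3$ for $\vp\ge0$. Hence
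\[
\gamma(\vp)\ge\frac1{4\vp}\quad\text{for }\vp\ge\frac1{\gamma_0},\qquad
\int_0^1\tau'\,d\vp=\frac13\log\frac{\gamma_0}{\gamma(1)}\le\frac L3+C .
\]

Let $(r,\omega)$ be polar coordinates about $(0,1)$ in the half strip $\vp>0$, with $\omega=0$ on the axis and $\omega=\pi/2$ on the top. Let $\rho(r)\in[0,1]$ be a cutoff equal to $1$ for $r\le1/2$ and to $0$ for $r\ge3/4$. Then $\Delta(\rho\omega)=\omega\Delta\rho$ is bounded. On the top, $\partial_\psi(\rho\omega)=\rho/\vp$ and $\Theta_\psi=\tau'\ge0$. Both $\Theta$ and $\rho\omega$ vanish on the axis, and $\Theta=O(r)$. Green's formula gives
\[
\int_0^{1/2}\frac{\Theta(\vp,1)}{\vp}\,d\vp\le\frac\pi2\int_0^1\tau'\,d\vp+C\le\frac{\pi L}6+C .
\]
Since $\cos\Theta\ge1-2\Theta/\pi$, it follows that
\[
\int_0^{1/2}\gamma\cos\theta\,d\vp\ge\frac14\int_{1/\gamma_0}^{1/2}\Big(1-\frac{2\Theta}\pi\Big)\frac{d\vp}\vp\ge\frac L6-C .
\]
On the other hand, fix $f\in C_c^\infty(\R)$ equal to $1$ on $[0,1/2]$. The inequality $\langle\cH f,f\rangle\ge0$ reads
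\[
\int\gamma\cos\theta\,f^2\le\langle Nf,f\rangle+2\int\theta ff'\le C .
\]
Therefore $L\le C$.
\end{proof}

\begin{lemma}\label{lem:gentle}
For every $\eps>0$ there is $\beta>0$ such that every flow of index zero, over any bump with $\max|b_x|\le\beta$, satisfies $|\theta|\le\eps$ in $S$ and $|A-\gamma|\le\eps$ on the top.
\end{lemma}
\begin{proof}
Consider flows of index zero over bumps $b_j$ with $\beta_j=\max|b_{j,x}|\to0$. By Lemma \ref{lem:Gamma}, the bounds \eqref{eq:reg} hold uniformly. By the maximum principle and interpolation, it is enough to show that $\theta_j\to0$ uniformly on the top. Suppose instead that $|\theta_j(\vp_j,1)|\ge c>0$ for some $\vp_j\ge0$.

Passing to a subsequence, either $\vp_j$ is bounded or $\vp_j\to\infty$. In the second case we translate by $\vp_j$. In both cases we obtain a locally uniform limit $(\theta,\gamma)$ with the following properties. The function $\theta\not\equiv0$ is harmonic in $S$, with $|\theta|\le\pi/2$. It vanishes on the bottom, because $|\theta_j|\le\beta_j+\pi\psi/2$. On the top, $\theta_\psi=\gamma\sin\theta$, $\gamma'=3\gamma^2\sin\theta$ and $0\le\gamma\le\Gamma$. Finally $Q\ge0$ on compactly supported functions that vanish on the bottom, with $A=\theta'+\gamma\cos\theta$.

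By reflection across the bottom, all derivatives of $\theta$ are bounded. If $\gamma$ vanished somewhere it would vanish identically, and reflection and Liouville's theorem would give $\theta\equiv0$. So $\gamma>0$.

\emph{Case 1: $\vp_j$ is bounded.} Then $\theta$ is odd. Let $\tau$ be the function with $\tau-i\theta$ holomorphic and $\tau=-\frac13\log\gamma$ on the top, and let $V=-e^\tau\sin\theta$. Then $V$ is harmonic, vanishes on the bottom and satisfies $V_\psi=AV$ on the top. Since $|(1/\gamma)'|\le3$ and $\nabla\tau$ is bounded, $|V|\le C(1+|\vp|)^{1/3}$.

We use the cutoff argument of \cite{BCN}. Let $\rho_R(\vp)=\rho(\vp/R)$, where $\rho\in C_c^\infty$ equals $1$ near $0$. Then
\[
Q(\rho_R|V|)=Q(\rho_RV)=\iint_SV^2|\nabla\rho_R|^2\le CR^{-1/3}.
\]
The Cauchy--Schwarz inequality for the non-negative form $Q$ shows that $Q(|V|,f)=0$ for all $f\in C_c^\infty(S)$. So $|V|$ is harmonic. It vanishes on the axis, hence $V\equiv0$ and $\theta\equiv0$, a contradiction.

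\emph{Case 2: $\vp_j\to\infty$.} Then $\Theta=-\theta\ge0$ in $S$, and $\gamma$ is non-increasing. Let $\gamma_-\in(0,\Gamma]$ be its limit at $-\infty$. Since $(1/\gamma)'=3\sin\Theta$, the function $\sin\Theta(\cdot,1)$ is integrable near $-\infty$. As its derivatives are bounded, $\Theta$ and $\Theta'$ tend to zero there, and so $A\to\gamma_-$. Translating test functions to $-\infty$, we get $\gamma_-\le\inf\operatorname{spec}N=1$. Thus $\gamma\le1$ everywhere.

The bounded function $g(\vp)=\int_0^1\psi\,\Theta\,d\psi$ satisfies
\[
\frac{d^2g}{d\vp^2}=(\Theta-\gamma\sin\Theta)\big|_{\psi=1}\ge0 .
\]
It is therefore constant. This forces $\Theta=0$ on the top, and again $\theta\equiv0$.
\end{proof}

The following compactness statement is proved in Appendix \ref{app}.
\begin{lemma}\label{lem:compact}
Let $b$ be a bump, and let $\eta_j$ be flows over $\kappa_jb$ with parameters $\alpha_j$. Assume either that $\kappa_j=1$ for all $j$, or that $\alpha_j=0$ and $\kappa_j\in(0,1]$ for all $j$. Assume also that $q_{0,j}\ge c$ and $|\eta_{j,x}|\le1/c$ for some $c>0$. Then, along a subsequence, $\kappa_j\to\kappa$, $\alpha_j\to\alpha<1$, and $\eta_j$ converges in every $1+H^k$ to a flow over $\kappa b$.
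\end{lemma}
We note one more inequality. The harmonic function $\psi-(y-b(0))/(\eta(0)-b(0))$ is non-negative in $\Omega$ by the maximum principle, and it vanishes at the crest. Hence
\begin{equation}\label{eq:crest}
\eta(0)\le b(0)+1/q_0 .
\end{equation}
For a flow of index zero we have $\alpha\le\Gamma q_0^3$, so that $1-q_0^2=2\alpha(\eta(0)-1)\le2\Gamma(b(0)q_0^3+q_0^2)$. Thus $q_0$ is bounded below in terms of $b(0)$ alone.

\subsection{The turning point}
\begin{lemma}\label{lem:fold}
There is an absolute constant $\eps_0\in(0,1)$ with the following property. Let $(\eta,\alpha)$ be a flow with $\mu=0$ and $|A-\gamma|\le\eps_0$. Then the flows near $(\eta,\alpha)$ form a smooth curve $(\eta_s,\alpha_s)$, with $\alpha_s=\alpha-cs^2+O(s^3)$ and $c>0$. Along this curve $\mu>0$ for $s<0$, and $n(\eta_s)=1$ for $s>0$.
\end{lemma}
\begin{proof}
By \eqref{eq:morse} we have $\alpha>0$. Let $\xi>0$ span the kernel of $\cH$. Since $\int w(\eta-1)\xi\,d\vp>0$, \eqref{eq:DB} shows that $\cB_\alpha$ is not in the range of $\cB_\eta$. By the implicit function theorem, the nearby zeros of $\cB$ form a smooth curve with $\psi_y\,\partial_s\eta_s|_{s=0}=\xi$ and $\alpha_s=\alpha+s^2\alpha_2+O(s^3)$.

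\emph{Step 1: a formula for $\alpha_2$.} We use the conformal variables of the flow $\eta$, extended smoothly across the surface. Only Taylor coefficients on $\psi=1$ will matter. Write the surface and the stream function of $\eta_s$ as
\[
\psi=1+s\xi+s^2\xi_2+O(s^3),\qquad\Psi=\psi-sv-s^2v_2+O(s^3),
\]
where $v$ and $v_2$ are harmonic in $S$ and vanish on the bottom. The condition $\Psi=1$ on the surface gives $v=\xi$, $v_\psi=A\xi$ and $\xi_2=v_2+A\xi^2$ on $\psi=1$. Bernoulli's condition becomes
\[
\Psi_\vp^2+\Psi_\psi^2=W-2(\alpha_s-\alpha)\frac{y-1}{q^2},\qquad W=\frac{1-2\alpha(y-1)}{q^2}.
\]
On $\psi=1$ we have $W=1$ and, by \eqref{eq:top}, $\partial_\psi\log W=-2A$. Since $\log q$ and $y$ are harmonic and $y_\vp^2+y_\psi^2=q^{-2}$, we also have $\Delta\log W=-4\gamma^2$ there. Hence $W_\psi=-2A$ and $W_{\psi\psi}=4(A^2-\gamma^2)$. Using $v_{\psi\psi}=-\xi''$, the terms of order $s^2$ in Bernoulli's condition read
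\[
A^2\xi^2+\xi'^2+2\xi\xi''-2Nv_2=-2A\xi_2+2(A^2-\gamma^2)\xi^2-2\alpha_2w(\eta-1),
\]
that is,
\[
2\cH v_2=(A^2+2\gamma^2)\xi^2+\xi'^2+2\xi\xi''+2\alpha_2w(\eta-1).
\]
We multiply by $\xi$ and integrate, to find
\begin{equation}\label{eq:K}
-2\alpha_2\int w(\eta-1)\xi=J:=\int\big[(A^2+2\gamma^2)\xi^3-3\xi\xi'^2\big].
\end{equation}

\emph{Step 2: $J>0$.} The vector field $2v_\psi\nabla v-|\nabla v|^2(0,1)$ is divergence free. Multiplying its divergence by $v$ and integrating, we get $\int\xi(A^2\xi^2-\xi'^2)=\iint_Sv_\psi|\nabla v|^2$. Therefore
\[
J=2\int(\gamma^2-A^2)\xi^3+3\iint_Sv_\psi|\nabla v|^2 .
\]
At height $\psi$, the derivatives $v_\psi$ and $v_\vp$ are obtained from $A\xi$ by the Fourier multipliers $\cosh(\psi D)/\cosh D$ and $i\sinh(\psi D)/\cosh D$. The first is a convolution with a probability density. The second is bounded on $L^3$, uniformly in $\psi$, by Mikhlin's theorem. Since $-\eps_0\le A\le\Gamma+1$, we obtain
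\[
\|\nabla v\|_{L^3(S)}\le C\|\xi\|_{L^3},\qquad\|(v_\psi)_-\|_{L^3(S)}\le\eps_0\|\xi\|_{L^3},
\]
with $C$ absolute. Also $\xi\le\int_0^1(v_\psi)_+\,d\psi$, so $\|(v_\psi)_+\|_{L^3(S)}\ge\|\xi\|_{L^3}$. Thus $J\ge(3-C\eps_0)\|\xi\|_{L^3}^3$, which is positive if $\eps_0$ is small. By \eqref{eq:K}, $\alpha_2<0$.

\emph{Step 3: the index.} Let $\mu_s$ be the lowest eigenvalue for $\eta_s$, and let $f_s>0$ be the normalized eigenfunction. Differentiate $\cB(\eta_s,\alpha_s)=0$, use \eqref{eq:DB} and pair with $f_s$. With all quantities evaluated at $\eta_s$, this gives
\[
\mu_s\langle f_s,\psi_y\,\partial_s\eta_s\rangle=(\partial_s\alpha_s)\langle f_s,w(\eta_s-1)\rangle .
\]
Both inner products are positive for small $s$. So $\mu_s$ has the sign of $-s$. The rest of the spectrum remains positive by continuity.
\end{proof}

\subsection{Proof of Proposition \ref{prop:steady}}
Let $\beta_0$ be given by Lemma \ref{lem:gentle} with $\eps=\eps_0$.

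\emph{The case $\alpha=0$.} There is at most one flow, by Lemma \ref{lem:comp}(ii) with $R=0$, and it has $\mu>0$ by \eqref{eq:morse}. On the top we have $q=1$ and $\theta_\psi=0$, so $|\eta_x|\le\max|b_x|$ by the maximum principle. The set of $\kappa\in[0,1]$ for which there is a flow over $\kappa b$ contains $0$. It is open by the implicit function theorem and closed by Lemma \ref{lem:compact}. Hence there is exactly one flow $\eta^0$ over $b$.

\emph{Proof of (a) and (b).} Let $\mathcal S$ be the set of flows $(\eta,\alpha)$ of index zero. It is compact, by Lemmas \ref{lem:gentle} and \ref{lem:compact} and the lower bound on $q_0$. Near a point with $\mu>0$, it is the graph of a smooth function of $\alpha$. Near a point with $\mu=0$, it is the half curve $s\le0$ of Lemma \ref{lem:fold}. Thus the projection $(\eta,\alpha)\mapsto\alpha$ is locally injective on $\mathcal S$, and every neighborhood in $\mathcal S$ of a point with $\alpha>0$ covers an interval $(\alpha-\epsilon,\alpha]$.

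The set of values of $\alpha$ with two or more preimages is compact, by local injectivity. It does not contain $0$, and it cannot have a positive minimum. So it is empty. In the same way, every component of the image of $\mathcal S$ contains $0$, and the image is an interval $[0,\alpha_c]$ with $0<\alpha_c<1$. The inverse map $\alpha\mapsto\eta^\alpha$ is continuous. At $\alpha_c$ we must have $\mu=0$, and (b) follows from Lemma \ref{lem:fold}.

Now let $\tilde h$ be the height function of any flow, with parameter $\tilde\alpha$, and let $h^\alpha$ be that of $\eta^\alpha$. Consider the set of $\alpha\le\min(\tilde\alpha,\alpha_c)$ for which $h^\alpha\le\tilde h$. It is closed, and it contains $0$ by Lemma \ref{lem:comp}(ii). If it contains some $\alpha<\tilde\alpha$, then $h^\alpha\not\equiv\tilde h$, because $\tilde\eta>1$ and the parameters differ. So $\eta^\alpha<\tilde\eta$ by Lemma \ref{lem:comp}(i), and all nearby values belong to the set by Lemma \ref{lem:comp}(ii). Hence the set is all of $[0,\min(\tilde\alpha,\alpha_c)]$. This proves (a).

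\emph{Proof of (c).} Let $Z$ be the set of all flows over $b$, and let $Z_0$ be the component of $(\eta^0,0)$. By Lemma \ref{lem:compact}, it suffices to show that $Z_0$ is not compact. Suppose that it is. Since $\cB$ is Fredholm, it is locally proper and $Z$ is locally compact. So $Z_0$ lies in a compact, relatively open subset $Z_1$ of $Z$. Choose a neighborhood $O$ of $Z_1$ in $(1+H^k)\times[0,1)$ on whose closure $\cB$ is proper, is Fredholm of index one and vanishes only on $Z_1$.

By the Sard--Smale theorem \cite{Smale}, there are arbitrarily small values of $\cB$ whose preimage in $O$ is a compact one-dimensional manifold with boundary in $\{\alpha=0\}$. Since $\eta^0$ is unique and non-degenerate, this boundary is a single point, which is impossible. \qed

\section{Linear stability analysis}\label{sec:linear}
In this section and the next, $\eta$ is any flow over any bump.
\subsection{Linearization of the equations}
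A mode $e^{\lambda t}(\zeta,\chi)$ consists of a harmonic function $\chi$, with vanishing normal derivative on the bottom, and a function $\zeta$ such that, on $y=\eta$,
\[
\lambda\zeta+\frac d{dx}(\vp_x\zeta)=\chi_y-\eta_x\chi_x,\qquad
\lambda\chi+\nabla\vp\cdot\nabla\chi+\zeta\,\partial_y\big(\tfrac12q^2+\alpha y\big)=0 .
\]
We pass to conformal variables, put $\xi=\psi_y\zeta$ and identify $\chi$ with its trace. Then $\chi_\psi=G\chi$ on the top, where $G=D\tanh D$. By \eqref{eq:top} the system becomes
\begin{equation}\label{eq:mode}
T\xi=G\chi,\qquad T\chi=-A\xi,\qquad\text{where }T=\partial+\lambda w,\quad\partial=\partial_\vp .
\end{equation}

From now on $\lambda>0$ and functions are real valued. The inverse of $T$ is
\[
T^{-1}g(\vp)=\int_{-\infty}^\vp\exp\Big(-\lambda\int_\sigma^\vp w\Big)g(\sigma)\,d\sigma .
\]
It maps $H^m$ to $H^{m+1}$. Since $w\ge1$, its kernel is at most $e^{-\lambda(\vp-\sigma)}$. Hence, for $a\in L^2$,
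\begin{equation}\label{eq:T}
\|\lambda T^{-1}\|_{L^2\to L^2}\le1,\qquad\|\lambda aT^{-1}\|_{HS}+\|\lambda T^{-1}a\|_{HS}\le2\sqrt\lambda\,\|a\|_{L^2},
\end{equation}
where $HS$ denotes the Hilbert--Schmidt norm. The operators
\[
B=T^{-1}\partial=I-\lambda T^{-1}w,\qquad C=\partial T^{-1}=I-\lambda wT^{-1},\qquad B_0=\partial(\partial+\lambda)^{-1}
\]
are bounded on $L^2$, uniformly in $\lambda$.

The following reduction is due to Lin \cite{Lin} for solitary waves. Suppose that $f\in H^{1/2}$ solves
\begin{equation}\label{eq:Lin}
Nf=CABf .
\end{equation}
Then $f\in H^\infty$ by a bootstrap. Set $\xi=Bf$ and $\chi=-T^{-1}A\xi$. We have $\partial\chi=-Nf$, so that $G\chi=-\partial N^{-1}\partial\chi=\partial f=T\xi$. Hence $(\xi,\chi)$ solves \eqref{eq:mode}. The map $f\mapsto\xi$ is injective, so independent solutions of \eqref{eq:Lin} give independent growing modes.

\subsection{Continuation to $\lambda=0$ and $\lambda=\infty$}
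Let $\cR f(\vp)=f(-\vp)$. The operator $CAB$ does not converge in norm as $\lambda\to0$. We remove this discontinuity by factoring out the constant coefficient part.
\begin{lemma}\label{lem:family}
There is a norm continuous family $K_\lambda$, $\lambda\in[0,\infty]$, of compact operators on $L^2(\R)$ such that:
\begin{enumerate}
\item[(i)] $\cR K_\lambda$ is self-adjoint;
\item[(ii)] $K_\infty=0$ and $I-K_0=(N-\alpha)^{-1/2}\,\cH\,(N-\alpha)^{-1/2}$;
\item[(iii)] for $0<\lambda<\infty$, the kernel of $I-K_\lambda$ is isomorphic to the space of solutions of \eqref{eq:Lin}.
\end{enumerate}
\end{lemma}
\begin{proof}
For $0<\lambda<\infty$ let
\[
P_\lambda=CAB-\alpha B_0^2=C(A-\alpha)B+\alpha(C-B_0)B+\alpha B_0(B-B_0),\qquad E_\lambda=N^{-1/2}P_\lambda N^{-1/2}.
\]
These operators are norm continuous in $\lambda$. We have
\begin{gather*}
C(A-\alpha)B=(A-\alpha)-\lambda wT^{-1}(A-\alpha)B-\lambda(A-\alpha)T^{-1}w,\\
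C-B_0=-\lambda B_0(w-1)T^{-1},\qquad B-B_0=-\lambda T^{-1}(w-1)B_0 .
\end{gather*}
By \eqref{eq:T}, $P_\lambda-(A-\alpha)$ is compact, with norm $O(\sqrt\lambda)$. Hence $E_\lambda$ is compact, and as $\lambda\to0$ it converges in norm to $E_0=N^{-1/2}(A-\alpha)N^{-1/2}$.

Next, $\|Bf\|_{L^2}$ is bounded both by a fixed multiple of $\|f\|_{L^2}$ and by $\lambda^{-1}\|f'\|_{L^2}$. Splitting frequencies at $\sqrt\lambda$ gives $\|BN^{-1/2}\|=O(\lambda^{-1/4})$ as $\lambda\to\infty$, and the same holds for $B_0$. So $E_\lambda\to E_\infty:=0$ in norm.

Let $\Sigma_\lambda$ be the Fourier multiplier with symbol
\[
\Big(1-\alpha\,\frac{\tanh\nu}\nu\Big(\frac{i\nu}{i\nu+\lambda}\Big)^2\Big)^{-1/2},\qquad\nu\in\R,
\]
where we take the principal branch, and $\Sigma_\infty=I$. Since $\alpha<1$, the operators $\Sigma_\lambda^{\pm1}$ are uniformly bounded. They preserve real functions. By dominated convergence, $\Sigma_\lambda$ and $\Sigma_\lambda^*$ are strongly continuous on $[0,\infty]$. As $E_\lambda$ is compact, the family
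\[
K_\lambda=\Sigma_\lambda E_\lambda\Sigma_\lambda
\]
is norm continuous on $[0,\infty]$. Property (ii) holds by construction. For (iii), observe that
\[
I-K_\lambda=\Sigma_\lambda N^{-1/2}(N-CAB)N^{-1/2}\Sigma_\lambda .
\]
Finally, since $w$ is even, $\cR T\cR=T^*$ and therefore $\cR C=B^*\cR$. Since $A$ is even, $\cR CAB=B^*(\cR A)B$ is self-adjoint. So is $\cR B_0^2$, and $\cR\Sigma_\lambda=\Sigma_\lambda^*\cR$. This proves (i).
\end{proof}

\subsection{Counting the growing modes}
We now prove the first assertion of Theorem \ref{thm:index}. Let $n=n(\eta)$. By Lemma \ref{lem:odd} and Lemma \ref{lem:family}(ii), the self-adjoint operator $I-K_0$ commutes with $\cR$, is positive definite on odd functions, and has exactly $n$ negative eigenvalues on even functions.

The set $\{K_\lambda\}$ is a compact set of compact operators. Hence there is an orthogonal projection $\Pi$ of finite rank, commuting with $\cR$, such that $\|\Pi^\perp K_\lambda\Pi^\perp\|\le1/2$ for all $\lambda\in[0,\infty]$. The operator $M_\lambda=\cR(I-K_\lambda)$ is self-adjoint, and $\Pi^\perp M_\lambda\Pi^\perp$ is invertible on $\operatorname{Ran}\Pi^\perp$. The Schur complements
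\[
F_\lambda=\Pi M_\lambda\Pi-\Pi M_\lambda\Pi^\perp(\Pi^\perp M_\lambda\Pi^\perp)^{-1}\Pi^\perp M_\lambda\Pi
\]
form a continuous family of symmetric matrices on $\operatorname{Ran}\Pi$, with $\dim\ker F_\lambda=\dim\ker(I-K_\lambda)$.

Let $d$ be the dimension of the odd part of $\operatorname{Ran}\Pi$. The matrix $F_\infty=\cR$ is invertible and has $d$ negative eigenvalues. The matrix $F_0$ is $\cR$ times the Schur complement of $I-K_0$. The block $\Pi^\perp(I-K_0)\Pi^\perp$ is positive definite, so this complement is positive definite on odd vectors and has $n$ negative eigenvalues on even vectors. Therefore $F_0$ has $d+n$ negative eigenvalues.

List the eigenvalues of $F_\lambda$ in increasing order. Those in positions $d+1,\dots,d+n$ are continuous in $\lambda$, negative at $\lambda=0$ and positive at $\lambda=\infty$. Each of them vanishes somewhere in $(0,\infty)$. Hence
\[
\sum_{0<\lambda<\infty}\dim\ker(I-K_\lambda)\ge n,
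\]
and Lemma \ref{lem:family}(iii) provides $n$ independent growing modes. \qed

\section{Nonlinear instability}\label{sec:nonlinear}
We prove the second assertion of Theorem \ref{thm:index}. Fix $k\ge4$, and let $X_1=H^k\times H^k$ and $X_0=H^{k-1}\times H^{k-1}$.

\subsection{The evolution equation}
For small $U=(\zeta,\varrho)\in X_1$, put $Y=\eta+\zeta$. Let $\Phi$ be the harmonic function in $\{b<y<Y\}$, with vanishing normal derivative on the bottom, such that $\Phi(x,Y(x))=\vp(x,\eta(x))+\varrho(x)$. Then \eqref{WW} is equivalent to $U_t=\mathcal F(U)$, where
\[
\mathcal F(U)=\Big(\Phi_y-Y_x\Phi_x,\ \ \tfrac12-\tfrac12|\nabla\Phi|^2-\alpha(Y-1)+\Phi_y(\Phi_y-Y_x\Phi_x)\Big)\Big|_{y=Y}
\]
and $\mathcal F(0)=0$.

The map $\mathcal F:X_1\to X_0$ is real analytic near $0$. To see this, choose a bounded linear operator $\mathcal E:H^k(\R)\to H^{k+1/2}(S)$ with $\mathcal E\zeta=\zeta$ on $p=1$ and $\mathcal E\zeta=0$ on $p=0$. Pull $\Phi$ back to $S$ by $(x,p)\mapsto(x,h+\mathcal E\zeta)$, and write the result as $\vp(x,h(x,p))+f$. Then $f$ solves an elliptic equation in divergence form, with a conormal condition on $p=0$ and with $f=\varrho$ on $p=1$. The coefficients are rational functions of $\nabla(h+\mathcal E\zeta)$, and the source terms vanish when $\zeta=0$. At $\zeta=0$ this boundary value problem is an isomorphism from $H^{k+1/2}(S)$ onto the corresponding space of data. Since $H^{k-1/2}(S)$ is an algebra, $f\in H^{k+1/2}(S)$ depends analytically on $U$. So does the trace of $\nabla\Phi-(1,0)$ in $H^{k-1}(\R)$.

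Let $\mathcal L=\mathcal F'(0)$. The substitution $\xi=\psi_y\zeta$, $\chi=\varrho-\vp_y\zeta$, followed by the passage from $x$ to $\vp$, is an isomorphism of $X_0$ and of $X_1$. It transforms $(\lambda-\mathcal L)U=g$ into
\begin{equation}\label{eq:res}
T\xi-G\chi=g_1,\qquad T\chi+A\xi=g_2,
\end{equation}
where $\|(g_1,g_2)\|_{X_0}$ is comparable to $\|g\|_{X_0}$, uniformly in $\lambda$.

\begin{lemma}\label{lem:res}
For every $\lambda>0$ the operator $\lambda-\mathcal L:X_1\to X_0$ is Fredholm of index zero. For large $\lambda$ it is invertible, and the norm of its inverse is bounded independently of $\lambda$.
\end{lemma}
\begin{proof}
Replacing $w$ by $1$ and $A$ by $\alpha$ changes \eqref{eq:res} by a compact operator. The new system has determinant $(\lambda+i\nu)^2+\alpha\nu\tanh\nu$. For real $\nu$ this never vanishes, and it is of size $\nu^2$ at infinity. So the new system is invertible, which proves the first claim.

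Differentiating $Tu=g$ and using \eqref{eq:T}, we get by induction $\|T^{-1}\|_{H^m\to H^m}\le C_m/\lambda$ for $\lambda\ge1$. The identity $u'=g-\lambda wu$ then gives $\|T^{-1}\|_{H^{k-1}\to H^k}\le C$. Now \eqref{eq:res} is equivalent to
\[
\chi=T^{-1}(g_2-A\xi),\qquad\xi+T^{-1}GT^{-1}A\xi=T^{-1}(g_1+GT^{-1}g_2).
\]
The operator $T^{-1}GT^{-1}A$ has norm $O(1/\lambda)$ on $H^k$. The second claim follows by a Neumann series.
\end{proof}

\subsection{Construction of the solution}
Let $n(\eta)\ge1$. By Section \ref{sec:linear} and Lemma \ref{lem:res}, the set of positive eigenvalues of $\mathcal L$ is non-empty and bounded. Choose one of them, $\lambda$, larger than half their supremum, and let $U_1=(\zeta_1,\varrho_1)$ be a real eigenvector of norm one. We have $\zeta_1\ne0$, since $\xi=0$ in \eqref{eq:mode} implies $\chi=0$. By Lemma \ref{lem:res},
\begin{equation}\label{eq:unif}
\sup_{j\ge2}\|(j\lambda-\mathcal L)^{-1}\|_{X_0\to X_1}<\infty .
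\end{equation}

For $i=0,1$, let $\mathcal W_i$ be the Banach space of power series $\mathbf U(z)=\sum_{j\ge1}U^{(j)}z^j$ with norm $\sum_j\|U^{(j)}\|_{X_i}$. By analyticity,
\[
\mathcal N(U):=\mathcal F(U)-\mathcal LU=\sum_{m\ge2}\mathcal F_m(U,\dots,U),
\]
where $\mathcal F_m:X_1^m\to X_0$ is multilinear with norm at most $C^m$. Through Cauchy products, $\mathcal N$ maps the ball of small radius $2\eps$ in $\mathcal W_1$ into $\mathcal W_0$. Its values are series of norm $O(\eps^2)$ with no linear term, and its Lipschitz constant is $O(\eps)$.

Let $\mathcal G$ multiply the $j$-th coefficient by $(j\lambda-\mathcal L)^{-1}$, for $j\ge2$. By \eqref{eq:unif}, the map
\[
\mathbf U\longmapsto\eps U_1z+\mathcal G\,\mathcal N(\mathbf U)
\]
is a contraction of that ball for small $\eps>0$. Its fixed point satisfies $\lambda z\partial_z\mathbf U=\mathcal L\mathbf U+\mathcal N(\mathbf U)$ for $|z|<1$. Therefore $U(t)=\mathbf U(e^{\lambda t})$ solves $U_t=\mathcal F(U)$ for $t<0$, and
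\[
U(t)=\eps e^{\lambda t}U_1+O(e^{2\lambda t})\qquad\text{in }X_1 .
\]
Since $\zeta_1\ne0$, a translation in time gives the solution required by Definition \ref{def:unstable}. This completes the proof of Theorem \ref{thm:index}, and hence of Theorem \ref{thm:main}. \qed

\begin{proof}[Proof of Corollary \ref{cor:small}]
For the solitary wave $\eta_*$, the function $V$ vanishes on the bottom. By \eqref{eq:jacobi}, its trace is a non-zero odd element of the kernel of $\cH$. The lowest eigenvalue has a positive eigenfunction, so it is negative. By the continuity of $A$, every flow close to $\eta_*$ has positive index, and Theorem \ref{thm:index} applies. The existence statement is the implicit function theorem for $\cB$ in the class of even functions.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:compact}}\label{app}
We have $c\le q_j\le1$ on the surface, so $\gamma_j\le c^{-3}$. By \eqref{eq:reg} and the Cauchy--Riemann equations, $\theta_j$ and $\tau_j$ are bounded in $C^m(\R\times[1/2,1])$ for every $m$. Together with \eqref{eq:crest} and the bound on the slope, this shows that $\eta_j$ is bounded in $C^m(\R)$. Also
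\[
\eta_j-\kappa_jb\ge\int_{1/2}^1h_{j,p}\,dp\ge c'>0,
\]
because $1/h_{j,p}\le q_j$ is bounded for $p\ge1/2$. Schauder estimates and Hopf's lemma in these uniformly regular domains bound $\psi_j$ in $C^m$ and $\psi_{j,y}$ from below. So $h_j$ is bounded in $C^m(\overline S)$, and $h_{j,p}$ is bounded below.

Along a subsequence, $\kappa_j\to\kappa$, $\alpha_j\to\alpha\in[0,1]$, and $h_j$ converges in $C^m_{loc}$ to a solution $h$ of \eqref{eq:h}. By Lemma \ref{lem:sym}, $h\ge p$, and $h$ is even and non-increasing for $x\ge0$. Hence, as $x\to\infty$, it converges with all its derivatives to a solution independent of $x$, that is, to $d\cdot p$ for some $d\ge1$.

\emph{The limit depth is $d=1$.} By \eqref{eq:h}, the flow force
\[
\int_0^1\frac{1-h_x^2}{2h_p}\,dp+\frac\eta2-\frac\alpha2(\eta-1)^2
\]
is independent of $x$ to the right of the support of $b$. It equals $1$ for each $h_j$, and hence for $h$. This identity and Bernoulli's condition give, as $x\to\infty$,
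\[
(d-1)^2\Big(\frac1d-\alpha\Big)=0,\qquad(d-1)\Big(\frac{d+1}{2d^2}-\alpha\Big)=0 .
\]
These equations force $d=1$. Since $p\le h_j(x,p)\le h_j(R,p)$ for $|x|\ge R$, the convergence $h_j\to h$ is uniform on $S$. By interpolation it holds in every $C^m(\overline S)$.

\emph{The limit parameter is $\alpha<1$.} Suppose that $\alpha=1$, so that $\kappa=1$. By Jensen's inequality and convexity,
\[
\int_0^1\Big(\frac12-\frac{1+h_x^2}{2h_p^2}\Big)dp\le\frac12-\frac1{2(\eta-b)^2}\le\frac12-\frac1{2\eta^2}-\frac b{\eta^3}\le\eta-1-\frac b{\eta^3}.
\]
Take $f=p\,\rho(x)$ in \eqref{eq:weak}, where $\rho\ge0$ is a cutoff equal to $1$ on $[-R,R]$ and to $0$ outside $[-R-1,R+1]$. We obtain
\[
\int\rho\,\frac b{\eta^3}\,dx\le\iint_S\frac{h_x}{h_p}\,p\,\rho_x\,dx\,dp .
\]
The right side tends to zero as $R\to\infty$. This contradicts $b\ge0$, $b\not\equiv0$.

\emph{The tails are uniformly small.} Let $g_j=h_j-p$, and let $\epsilon>0$. For large $R$ and $j$, we have $b=0$ and $|g_j|+|\nabla g_j|\le\epsilon$ on $x\ge R$. Take $f=\rho^2g_j$ in \eqref{eq:weak}, where now $\rho=0$ for $x\le R$ and $\rho=1$ for $x\ge R+1$. Since $g_j(x,1)^2\le\int_0^1g_{j,p}^2\,dp$, we get
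\[
(1-\alpha_j-C\epsilon)\iint_S\rho^2|\nabla g_j|^2\le C\iint_{R<x<R+1}|g_j||\nabla g_j|\le C\epsilon^2 .
\]
As $\alpha<1$, the tails of $g_j$ are uniformly small in $H^1$. By \eqref{eq:h}, in this region $g_j$ solves a homogeneous linear elliptic problem with an oblique boundary condition and uniformly smooth coefficients. Local elliptic estimates show that the tails are uniformly small in every $H^m$. Thus $h_j-p\to h-p$ in every $H^m(S)$, and the limit is a flow. \qed

\end{document}
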